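\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newcommand{\defi}[1]{\textbf{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\width}{width}
\DeclareMathOperator{\cw}{cw}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Ad}{Ad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{The Gromov width of toric manifolds and the lattice width}
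\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hwang, Lee and Suh computed the Gromov width of a generalized Bott manifold from the inequalities defining its moment polytope. Their answer is the lattice width of the polytope, which for other toric manifolds can exceed the Gromov width. We prove that the formula holds for every closed symplectic toric manifold of dimension~$2n$ after multiplying by~$\C^k$, where $k$ depends only on~$n$. Without stabilization, we prove that the Gromov width is at least $\frac{n+1}{2n}$ times the lattice width. This constant is optimal whenever $n+1$ is prime.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $B^{2n}(a)=\{z\in\C^n \mid \pi|z|^2\le a\}$ be the ball of capacity~$a$. The \defi{Gromov width} of a symplectic manifold $(M,\omega)$ of dimension~$2n$ is
\[
w_G(M):=\sup\{a \mid B^{2n}(a)\text{ embeds symplectically into }M\}.
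\]
Gromov's nonsqueezing theorem~\cite{Gr85} shows that this invariant is not governed by volume alone. Upper bounds usually come from $J$-holomorphic spheres, and lower bounds from constructions of balls.

A closed symplectic toric manifold~$M$ is determined by its moment polytope~\cite{Del88}
\begin{equation}\label{eq:P}
P=\{p\in\R^n \mid \langle p,\eta_i\rangle\le\kappa_i \quad\text{for } i=1,\dots,d\},
\end{equation}
where the $\eta_i\in\Z^n$ are the primitive outer normals of the facets. One would like to read $w_G(M)$ from these data. Call a nonzero vector $\mathbf a\in\Z^d_{\ge0}$ a \defi{relation} if $\sum a_i\eta_i=0$, and call $\sum a_i\kappa_i$ its \defi{area}. The least area of a relation is the \defi{lattice width}
\[
\width(P):=\min_{u\in\Z^n\setminus\{0\}}\width_u(P),\qquad
\width_u(P):=\max_{q,q'\in P}\langle q-q',u\rangle,
\]
see Lemma~\ref{lem:relation}. In this language, the main theorem of Hwang, Lee and Suh~\cite{HLS} says that $w_G(M)=\width(P)$ for generalized Bott manifolds. They also gave a toric surface for which this equality fails. Our main theorem is that the failure always disappears after stabilization.

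\begin{theorem}\label{thm:main}
For every $n$ there is an integer $k(n)$ with the following property. If $M$ is any closed symplectic toric manifold of dimension~$2n$, with moment polytope~\eqref{eq:P}, then for all $k\ge k(n)$
\[
w_G(M\times\C^k)=\width(P)=\min\Big\{\sum a_i\kappa_i \;\Big|\; \mathbf a\text{ is a relation}\Big\}.
\]
\end{theorem}

Our second theorem says how far the formula can fail for $M$ itself. Let $\nu(P)$ be the least number $\nu$ such that $-(P-p)\subset\nu(P-p)$ for some $p\in P$. Then $1\le\nu(P)\le n$, as one sees by taking for $p$ the center of mass. We have $\nu(P)=1$ exactly when $P$ is centrally symmetric.

\begin{theorem}\label{thm:bound}
Every closed symplectic toric manifold $M$ of dimension~$2n$ satisfies
\[
\frac{n+1}{2n}\width(P)\le\frac12\Big(1+\frac1{\nu(P)}\Big)\width(P)\le w_G(M)\le\width(P).
\]
If $n+1$ is prime, the constant $\frac{n+1}{2n}$ cannot be increased. In particular, $\frac12$ is the best constant valid in all dimensions.
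\end{theorem}

The proof also gives the formula of~\cite{HLS}, without stabilization, in two further cases.

\begin{corollary}\label{cor:equal}
We have $w_G(M)=\width(P)$ if $P$ is centrally symmetric, or if only one relation has area less than $2\width(P)$.
\end{corollary}

We now describe earlier work. The inequality $w_G(M)\le\width(P)$ is due to Lu~\cite{Lu06} in the Fano case and to Bonala and Cupit-Foutou~\cite{BC} in general. It had been asked for in~\cite{HLS} and conjectured in~\cite{AHN}. Equality was proved for graph associahedra by Choi and Hwang~\cite{CH}, and for generalized permutohedra and toric Fano threefolds by Ito~\cite{Ito26}. For arbitrary~$P$, the best lower bound that we know of is $\width(P)/n$. It follows from the estimate of Ambro and Ito for Seshadri constants~\cite[Theorem~4.10]{AI} together with~\cite{MP94}. For $n=2$, Ito~\cite{Ito24} obtained the sharp constant~$3/4$, which is the case $n=2$ of the constant in Theorem~\ref{thm:bound}. Stabilization is known to increase some Gromov widths, by an example of Lalonde discussed in~\cite{CH}. We know of no earlier computation of the stabilized width for general toric manifolds.

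Theorem~\ref{thm:bound} rests on Proposition~\ref{prop:segments}. This adapts the construction by which OpenAI~\cite{OAI} proved that $\Int K\times\Int K^\circ$ has Gromov width~$4$ for symmetric convex bodies~$K$. The scheme of the proof, and Lemma~\ref{lem:ball}, are taken from that paper. The symmetric case of Corollary~\ref{cor:equal} can also be deduced from~\cite{OAI} and~\cite{BC}. What we add is an asymmetric version of the planar estimate of~\cite{OAI}, which removes the need for symmetry.

Theorem~\ref{thm:main} follows from Proposition~\ref{prop:stable}, whose proof is independent of Section~\ref{sec:lower}. Double points of a symplectic immersion can sometimes be removed by displacing them in additional coordinates, as in the work of Guth~\cite{Guth} and Hind and Kerman~\cite{HK}. We do this with the moment map of the unitary group, which distinguishes any two points not lying on one Hopf circle. We apply it to a version of the embeddings of Traynor and Schlenk~\cite{Tr,Sch}, in which the lattice width controls whether a Hopf circle can meet itself.

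We do not obtain an exact formula for the unstabilized width of every toric manifold, and our $k(n)$ is very large. Section~\ref{sec:examples} contains examples, a negative answer to a question from~\cite{HLS}, and the remaining problems. References to numbered statements of~\cite{HLS} are to its first arXiv version.

\section{Symplectic toric manifolds}

We write $T^n=\R^n/\Z^n$ and use the form $\sum dx_i\wedge dp_i$ on $\R^n\times\R^n$ and its quotients. Action-angle coordinates identify an open subset of $M$ with $T^n\times\Int P$. Our lower bounds use only this subset. The following lemma is \cite[Proposition~3.9]{AHN}; we need its proof later.

\begin{lemma}\label{lem:relation}
The least area of a relation is $\width(P)$.
\end{lemma}

\begin{proof}
Let $h(u)=\max_{p\in P}\langle p,u\rangle$. For $u\in\Z^n\setminus\{0\}$, write $u$ and $-u$ as non-negative integer combinations of the generators of the cones of the normal fan that contain them. The sum of the two coefficient vectors is a relation $\mathbf a(u)$, of area $h(u)+h(-u)=\width_u(P)$.

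Conversely, let $\mathbf a$ be a relation with $a_j\ge1$. Then $-\eta_j=\sum_i(a_i-\delta_{ij})\eta_i$, so $h(-\eta_j)\le\sum a_i\kappa_i-\kappa_j$. Hence $\width_{\eta_j}(P)\le\sum a_i\kappa_i$.
\end{proof}

\begin{definition}
A \defi{chord through} $p\in P$ is a segment $[q,q']\subset P$ containing~$p$. Let $\|u\|_p$ be the maximum of $|\langle q-q',u\rangle|$ over all chords through~$p$. This is a norm on~$\R^n$. The \defi{chord width} of $P$ is
\[
\cw(P):=\sup_{p\in P}\ \min_{u\in\Z^n\setminus\{0\}}\|u\|_p.
\]
\end{definition}

\begin{lemma}\label{lem:cw}
We have $\|u\|_p\ge\frac12\width_u(P)$ for all $p$ and $u$. Moreover, $\cw(P)\ge\frac12\big(1+\frac1{\nu(P)}\big)\width(P)$.
\end{lemma}

\begin{proof}
Some $q\in P$ satisfies $|\langle q-p,u\rangle|\ge\frac12\width_u(P)$, and $[p,q]$ is a chord through~$p$. If $-(P-p)\subset\nu(P-p)$, this chord extends beyond $p$ to the point $p-(q-p)/\nu$.
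\end{proof}

\section{Lower bounds}\label{sec:lower}

In this section we prove $w_G(M)\ge\cw(P)$. The main step is the following.

\begin{proposition}\label{prop:segments}
Let $v_1,\dots,v_l$ span $\R^n$, and let $\alpha_j,\beta_j\ge0$ satisfy $\alpha_j+\beta_j=1$. Let $U$ be an open set containing the convex hull $Q$ of the segments $[-\beta_jv_j,\alpha_jv_j]$. Then for every $a<1$ the ball $B^{2n}(a)$ embeds symplectically into
\[
\{x\in\R^n \mid |\langle v_j,x\rangle|<\tfrac12\text{ for all }j\}\times U.
\]
\end{proposition}

We need two lemmas. For $\alpha=\beta=\frac12$, the domain in the first lemma is that of Gross~\cite{Gross}, and the estimate is the slice estimate of~\cite{OAI}. We write $\zeta=s+it$.

\begin{lemma}\label{lem:lens}
Let $\alpha,\beta>0$ with $\alpha+\beta=1$. There is a conformal map $g$ from a bounded convex domain $D\subset\{|s|<\frac12\}$ onto the unit disk, with $0\in D$ and $g(0)=0$, which has the following property. For every $\eps>0$ and all large integers $m$, there is a smooth function $J$ on $D$ with
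\[
\partial_tJ=\varrho:=\frac m\pi|g|^{2m-2}|g'|^2,\qquad
-\beta|g|^{2m}-\eps\le J\le\alpha|g|^{2m}+\eps.
\]
\end{lemma}

\begin{proof}
Put $A=e^{i\pi\alpha}$ and $c=1/(2\pi^2\alpha\beta)$. On the unit disk define
\[
\Lambda(w)=\log(1-\bar Aw)-\log(1-Aw),\qquad
F(w)=2ic\sum_{j\ge1}\frac{\sin(j\pi\alpha)}{j^2}w^j,
\]
so that $wF'=c\Lambda$. The function $\Lambda$ maps the disk conformally onto the strip $-\pi\alpha<\Im\Lambda<\pi\beta$, and $\Lambda(0)=0$. The strip is starlike, so $\Re(w\Lambda'/\Lambda)>0$. By Alexander's theorem \cite[Theorem~2.12]{Duren}, $F$ maps the disk conformally onto a convex domain~$D$. Since $F$ is continuous on the closed disk, $D$ is bounded. Let $g=F^{-1}$.

The points $A$ and $\bar A$ cut the unit circle into an arc of length $2\pi\beta$, on which $\Im\Lambda=-\pi\alpha$, and an arc of length $2\pi\alpha$, on which $\Im\Lambda=\pi\beta$. The angular derivative of $\Re F$ is $-c\Im\Lambda$. So $\Re F$ increases linearly by~$1$ along the first arc and decreases linearly by~$1$ along the second. Its mean is zero, hence $D\subset\{|s|<\frac12\}$.

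Put $w=g(\zeta)$. From $\partial_tw=iw/(c\Lambda)$ we obtain
\begin{equation}\label{eq:vertical}
\partial_t\Im\Lambda=\frac1c\Re\frac{w\Lambda'}{\Lambda}>0,\qquad
\partial_t|w|^{2m}=\frac{2m|w|^{2m}\Im\Lambda}{c|\Lambda|^2}=\frac{\Im\Lambda}{\pi\alpha\beta}\,\varrho .
\end{equation}
On each vertical chord of $D$ the function $|w|$ has an interior minimum, and $\Im\Lambda=0$ there. By~\eqref{eq:vertical} this zero $t_0(s)$ is unique and depends smoothly on~$s$. Define $J(s,t)=\int_{t_0(s)}^t\varrho(s,t')\,dt'$.

Fix $\vartheta\in(0,1)$ and let $I=\{w \mid -\vartheta\pi\alpha\le\Im\Lambda(w)\le\vartheta\pi\beta\}$. By~\eqref{eq:vertical}, the part of the integral on which $w\notin I$ lies between $-\beta|g(\zeta)|^{2m}/\vartheta$ and $\alpha|g(\zeta)|^{2m}/\vartheta$. On the remaining part we use $\Im\Lambda$ as the variable of integration. It ranges over an interval of length less than $\pi$, so this part has absolute value at most
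\[
E_m:=\frac1c\sup_{w\in I}\frac{m|w|^{2m-2}}{\Xi(w)},\qquad
\Xi(w):=\Big|\frac{\Lambda}{w}\Big|^2\Re\frac{w\Lambda'}{\Lambda}.
\]
The function $\Xi$ is continuous and positive on the disk. Since $\vartheta$ can be taken close to~$1$, it suffices to show that $E_m\to0$ for fixed~$\vartheta$.

The functions $m|w|^{2m-2}(1-|w|^2)$ are bounded by~$1$ and tend to zero locally uniformly. So it is enough to prove that $(1-|w|^2)\Xi(w)\to\infty$ as $|w|\to1$ within~$I$. The closure of $I$ meets the circle only at $A$ and $\bar A$. As $I$ and $\Xi$ are invariant under conjugation, we may assume $w\to A$. Write $1-\bar Aw=\delta e^{i\varphi}$ with $|\varphi|<\pi/2$. Then $\Im\Lambda=\varphi+\frac\pi2-\pi\alpha+o(1)$, so $\cos\varphi$ stays bounded away from zero in~$I$. Moreover,
\[
\Lambda=\log\delta+O(1),\qquad w\Lambda'=-\delta^{-1}e^{-i\varphi}+O(1),\qquad 1-|w|^2=2\delta\cos\varphi-\delta^2.
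\]
Hence $(1-|w|^2)\Re(w\Lambda'\bar\Lambda)=2\cos^2\varphi\,\log(1/\delta)+O(1)\to\infty$. Since $\Re(w\Lambda'\bar\Lambda)=|w|^2\Xi$, this proves the lemma.
\end{proof}

We use the normalization $dd^c=\frac{i}{2\pi}\partial\bar\partial$, so that $dd^c(\pi|z|^2)$ is the standard form. The next lemma is a rescaled form of the holomorphic ball theorem in \cite[Section~2]{OAI}. We recall the proof.

\begin{lemma}\label{lem:ball}
Let $f\colon\Omega\to\C^l$ be holomorphic on an open set $\Omega\subset\C^n$, with $f^{-1}(0)=\{0\}$ and $|f(z)|=O(|z|^m)$ at the origin. Put $\tau=|f|^2$, and assume that $\{\tau\le b\}$ is compact for every $b<1$. Then for $a<1$ and $\delta>0$ the ball $B^{2n}(a)$ embeds symplectically into $V=\{\tau<1\}$ with the form $dd^c(\tau/m+\pi\delta|z|^2)$.
\end{lemma}

\begin{proof}
Choose $a<a'<b<b'<1$. Let $\chi$ be a smooth increasing convex function on $\R$ which equals $e^t$ for $t\ge\log b'$ and is affine of slope $b$ near $-\infty$. Since $\log\tau$ is plurisubharmonic, the function $\psi=\chi(\log\tau)/m+\pi\delta|z|^2$ is strictly plurisubharmonic on $V\setminus\{0\}$. Near the origin, $\psi\le b\log|z|^2+O(1)$.

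Take $r_0>0$ with $\{|z|\le r_0\}\subset V$, and put $\psi_\eps=a'\log(|z|^2+\eps^2)-C$. Choose $C$ so that $\psi_\eps<\psi-2$ on $|z|=r_0$ for all $\eps\le1$. As $a'<b$, there is $r_1>0$, independent of $\eps$, such that $\psi_\eps>\psi+2$ on $0<|z|\le r_1$. On $|z|<r_0$, replace $\psi$ by the regularized maximum of $\psi$ and $\psi_\eps$. We obtain a smooth strictly plurisubharmonic function $\tilde\psi$ on $V$ which equals $\psi_\eps$ on $|z|<r_1$.

The map $z\mapsto\sqrt{a'/\pi}\,z/\sqrt{|z|^2+\eps^2}$ identifies $(\{|z|<r_1\},dd^c\tilde\psi)$ with the open ball of capacity $a'r_1^2/(r_1^2+\eps^2)$. This exceeds $a$ for small~$\eps$. Finally, $\tilde\psi$ equals $\tau/m+\pi\delta|z|^2$ outside a compact subset of~$V$. Moser's argument, applied to the linear path of K\"ahler forms, shows that the two forms are symplectomorphic.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:segments}]
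Since $U$ is open, we may assume that all $\alpha_j,\beta_j$ are positive. Apply Lemma~\ref{lem:lens} to each pair $(\alpha_j,\beta_j)$, with a small $\eps$ and a common large~$m$. We obtain $D_j$, $g_j$, $\varrho_j$ and $J_j$. For $z=x+iy\in\C^n$ put $\zeta_j=\langle v_j,x\rangle+i\langle v_j,y\rangle$, and define
\[
\Omega=\{z \mid \zeta_j\in D_j\text{ for all }j\},\qquad f=\big(g_j(\zeta_j)^m\big)_{j=1}^l.
\]
Because the $v_j$ span $\R^n$, the convex set $\Omega$ is bounded and $f$ satisfies the hypotheses of Lemma~\ref{lem:ball}. Consider
\[
\Phi(x+iy)=\Big(x,\ \sum_jJ_j(\zeta_j)\,v_j+\delta y\Big).
\]
The pullback of $\sum dx_i\wedge dp_i$ under $\Phi$ is
\[
\sum_j\varrho_j(\zeta_j)\,d\Re\zeta_j\wedge d\Im\zeta_j+\delta\sum_idx_i\wedge dy_i=dd^c(\tau/m+\pi\delta|z|^2).
\]
For fixed $x$, the second component of $\Phi$ is defined on a convex set and has positive definite derivative in~$y$. Hence $\Phi$ is a symplectic embedding.

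The first component satisfies $|\langle v_j,x\rangle|<\frac12$. Next, write $J_j=|g_j|^{2m}c_j+e_j$ with $c_j\in[-\beta_j,\alpha_j]$ and $|e_j|\le\eps$. On $V$ we have $\sum|g_j|^{2m}<1$. Since $0\in Q$, it follows that $\sum|g_j|^{2m}c_jv_j\in Q$. Thus the second component lies in $U$ when $\eps$ and $\delta$ are small. Now apply Lemma~\ref{lem:ball}.
\end{proof}

\begin{proposition}\label{prop:lower}
We have $w_G(T^n\times\Int P)\ge\cw(P)$.
\end{proposition}

\begin{proof}
Let $0<c<\cw(P)$. Choose a slightly smaller homothetic copy $P'\subset\Int P$ and a point $p\in P'$ such that, computed in~$P'$, the minimum of $\|u\|_p$ over $\Z^n\setminus\{0\}$ exceeds~$c$. By compactness of the unit sphere, finitely many chords approximate the norm $\|\cdot\|_p$ within any factor. So there are chords $[q_j,q_j']$ of $P'$ through $p$ whose vectors $v_j=q_j-q_j'$ span $\R^n$ and satisfy
\begin{equation}\label{eq:inject}
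\max_j|\langle v_j,u\rangle|\ge c\quad\text{for all }u\in\Z^n\setminus\{0\}.
\end{equation}
Apply Proposition~\ref{prop:segments} to these chords, translated by $-p$, and multiply $x$ by~$c$. Every ball of capacity less than $c$ then embeds into $\{|\langle v_j,x\rangle|<c/2\text{ for all }j\}\times\Int P$. By~\eqref{eq:inject} the first factor injects into~$T^n$.
\end{proof}

\section{Lower bounds after stabilization}

The goal of this section is the following proposition.

\begin{proposition}\label{prop:stable}
There is an integer $k=k(n)$ such that, for every polytope $P\subset\R^n$ with $\width(P)=1$ and every $a<1$, the ball $B^{2n+2k}(a)$ embeds symplectically into $T^n\times\Int P\times\C^k$.
\end{proposition}

We first replace $P$ by a simplex of higher dimension. We then immerse a ball so that its double points stay away from Hopf circles. Finally we separate the double points in additional coordinates. Put $N=n+1+2(2n)^n$.

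\begin{lemma}\label{lem:points}
There are points $b_1,\dots,b_N\in P$, affinely spanning $\R^n$, with the following property. Let $b_0$ be their average. Then for every $u\in\Z^n\setminus\{0\}$ the numbers $u_j=\langle b_j-b_0,u\rangle$ satisfy
\begin{equation}\label{eq:range}
\max_ju_j-\min_ju_j\ge1,\qquad\max_ju_j\ge\frac1N,\qquad\min_ju_j\le-\frac1N.
\end{equation}
\end{lemma}

\begin{proof}
Begin with the vertices of a simplex $S\subset P$ of maximal volume. A translate of $-nS$ contains $P$, so the first inequality holds whenever $\width_u(P)\ge n$. The vectors with $\width_u(P)<n$ are pairwise incongruent modulo~$2n$, by the triangle inequality and $\width(P)=1$. So there are at most $(2n)^n$ of them. For each, add points of $P$ where $u$ is maximal and minimal, and repeat points if necessary to reach~$N$. The other two inequalities follow from the first one and $\sum u_j=0$.
\end{proof}

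Let $\Gamma\subset\R^N$ be the discrete group of vectors $(u_1,\dots,u_N)$ with $u\in\Z^n$, and set
\[
Z=(\R^N/\Gamma)\times\Big\{p\in\R^N \;\Big|\; p_j>0,\ \sum p_j<1\Big\}.
\]
The map $L(p)=\sum p_j(b_j-b_0)$ is onto $\R^n$. Complete it to an isomorphism $\hat L\colon\R^N\to\R^n\times\R^{N-n}$. Then $\hat L^{-T}\Gamma=\Z^n\times\{0\}$, and $(x,p)\mapsto(\hat L^{-T}x,\hat Lp+(b_0,0))$ defines a symplectic embedding
\begin{equation}\label{eq:Z}
Z\hookrightarrow T^n\times\Int P\times\C^{N-n}.
\end{equation}

The next lemma sends circles to approximate rectangles, as in~\cite{Tr,Sch}. We also need to control the speed at which they are traversed.

\begin{lemma}\label{lem:planar}
There is an area preserving embedding $(X,Y)\colon\C\to(-\frac12,\frac12)\times\R$ such that, with $r=\pi|z|^2$ and $\dot X(z)=\frac{d}{ds}\big|_{s=0}X(e^{-2\pi is}z)$,
\[
-\sqrt r\le Y\le r+4\sqrt r,\qquad|\dot X|\le16\sqrt r,\qquad\dot X\le1-\frac1{16\sqrt{1+r}}.
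\]
\end{lemma}

\begin{proof}
Define a diffeomorphism $\phi$ of $\R$ by $\phi(0)=0$ and $\phi'(y)=y+\sqrt{y^2+\frac1{16}}+\frac14$. With $y_+=\max(y,0)$, we have $2y_++\frac14\le\phi'(y)\le2y_++\frac12$. On $(-\frac12,\frac12)\times\R$ consider
\[
G(x,p)=y^2+\tan^2\pi x,\qquad y=\phi^{-1}(p).
\]
This function is proper, and its only critical point is a nondegenerate minimum. Let $A(E)$ be the area of $\{G\le E\}$. By the isochore Morse lemma~\cite{CV} near the minimum and action-angle coordinates elsewhere, there is an area preserving diffeomorphism $(X,Y)$ from $\C$ onto the strip with $A(G(X,Y))=r$. The rotation $e^{-2\pi is}$ is the Hamiltonian flow of~$r$. Hence, writing $E=G(X,Y)$,
\[
\dot X=\partial_p(A\circ G)=A'(E)\,\frac{2y}{\phi'(y)}.
\]

To estimate $A'$, put $b=(1+E)^{-1/2}$ and $y(x)=\sqrt{E-\tan^2\pi x}$. The interval on which $y(x)$ is defined has length $1-\frac2\pi\arcsin b$, which lies in $[1-b,1-\frac2\pi b]$. Also $\int dx/y(x)=b$. Since $2y+\frac12\le\phi'(y)+\phi'(-y)\le2y+1$ for $y\ge0$, we get
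\[
1-\frac34b\ \le\ A'(E)=\int\frac{\phi'(y(x))+\phi'(-y(x))}{2y(x)}\,dx\ \le\ 1-\frac18b.
\]
It follows that $E\le4r$ and $E\le r+\frac32\sqrt E\le r+3\sqrt r$. The assertions now follow from $|y|\le\sqrt E\le2\sqrt r$, together with
\[
-\tfrac12|y|\le\phi(y)\le y^2+\tfrac12|y|,\qquad\frac{2y}{\phi'(y)}\le1,\qquad\Big|\frac{2y}{\phi'(y)}\Big|\le8|y|.\qedhere
\]
\end{proof}

For $z\in\C^N$ write $r_j=\pi|z_j|^2$, $r(z)=(r_1,\dots,r_N)$ and $\rho=\sum r_j$. For $\eps>0$ define a symplectic immersion $f_\eps\colon\C^N\to(\R^N/\Gamma)\times\R^N$ by
\[
x_j=X(z_j/\eps),\qquad p_j=\eps^2Y(z_j/\eps)+\eps.
\]
These formulas define an embedding into $\R^N\times\R^N$. So at a double point of $f_\eps$, the two values of $x$ differ by a nonzero element of~$\Gamma$. By Lemma~\ref{lem:planar},
\begin{equation}\label{eq:inZ}
f_\eps(z)\in Z\quad\text{whenever }\rho+5N\eps\le1.
\end{equation}
Put $\eps(\rho)=(1-\rho)/(10N)$. We give $\mathfrak g=\mathfrak u(N)$ the invariant inner product $\Re\operatorname{tr}(\xi\xi'^*)$, and let $\mu(z)=\frac i2zz^*\in\mathfrak g$ be the moment map of the action of $U(N)$ on $\C^N$.

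\begin{lemma}\label{lem:hopf}
There is $c_0>0$, depending only on $N$, with the following property. Suppose that $z\ne z'$, $r(z)=r(z')$, $\rho<1$ and $f_{\eps(\rho)}(z)=f_{\eps(\rho)}(z')$. Then $|\mu(z)-\mu(z')|\ge c_0(1-\rho)$.
\end{lemma}

\begin{proof}
Below, $c_1,c_2,c_3$ are positive constants depending only on $N$, and $\eps=\eps(\rho)$. There is $u\ne0$ such that $X(z_l'/\eps)-X(z_l/\eps)=u_l$ for all~$l$. Choose $i,j$ with $u_i$ minimal and $u_j$ maximal. Write $z_l'=e^{-2\pi is_l}z_l$ with $0\le s_l<1$.

Let $l\in\{i,j\}$. Then $|u_l|\ge1/N$ by~\eqref{eq:range}, so $r_l>0$. Put $e_l=\eps/\sqrt{r_l}$. The function $s\mapsto X(e^{-2\pi is}z_l/\eps)$ has period~$1$, and its derivative has absolute value at most $16/e_l$. Therefore
\begin{equation}\label{eq:ramp}
\min(s_l,1-s_l)\ge\frac{e_l}{16N}.
\end{equation}
In particular $e_l\le8N$. The last inequality of Lemma~\ref{lem:planar} then bounds the derivative above by $1-c_1e_l$. Integrating over $[0,s_j]$ and $[s_i,1]$ gives
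\[
u_j\le(1-c_1e_j)s_j,\qquad-u_i\le(1-c_1e_i)(1-s_i).
\]
By~\eqref{eq:range}, both $s_j$ and $1-s_i$ are at least $1/N$, and $u_j-u_i\ge1$. Adding the two inequalities, we find $s_j-s_i\ge c_1(e_i+e_j)/N$. On the other hand, \eqref{eq:ramp} gives $s_j-s_i\le1-(e_i+e_j)/(16N)$. So the distance between $s_i$ and $s_j$ in $\R/\Z$ is at least $c_2(e_i+e_j)$.

Choose $h$ with $r_h\ge\rho/N$. For one index $l\in\{i,j\}$, the distance between $s_l$ and $s_h$ is at least $c_2e_l$. The $(l,h)$ entry of $\mu(z)-\mu(z')$ then has modulus
\[
\frac{\sqrt{r_lr_h}}{2\pi}\,\big|1-e^{2\pi i(s_h-s_l)}\big|\ge\frac{2c_2}{\pi}\,\eps\sqrt{r_h}\ge c_3(1-\rho)\sqrt\rho.
\]
Finally, $\sqrt\rho\ge\eps/e_l\ge(1-\rho)/(80N^2)$. Thus $\rho$ is bounded below by a positive constant depending only on~$N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
Identify $\mathfrak g$ with $\R^{N^2}$ by an orthonormal basis. Let $R(\xi)\colon\mathfrak g\to\mathfrak g$ be the right-trivialized differential of $\exp$ at~$\xi$. Choose $\delta>0$ such that $\|R(\xi)-\mathrm{id}\|\le\frac12$ for $|\xi|\le\delta$. Fix an integer
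\begin{equation}\label{eq:m}
m>\frac{6N}{\delta c_0},
\end{equation}
and put $k=2N-n+mN^2$. All these numbers depend only on~$n$. We use the coordinates
\[
z\in\C^N,\qquad(\theta,t)\in\mathfrak g^m\times\mathfrak g^m,\qquad(\varphi,\tau)\in\R^N\times\R^N
\]
on $\C^{n+k}$. The symplectic form is the differential of
\[
\lambda=\tfrac12\Im(z^*dz)-\langle t,d\theta\rangle-\langle\tau,d\varphi\rangle.
\]
We write $\theta=(\theta^1,\dots,\theta^m)$, and $|\cdot|_1$ denotes the sum of the absolute values of all coordinates. Let $0<\eta\le(1-a)/2$. We map $B^{2n+2k}(a)$ to $Z\times\C^{mN^2+N}$ in four steps. Coordinates that are not mentioned are left unchanged, and none of the first three steps changes $\rho=\pi|z|^2\le a$.

\medskip
\noindent\emph{Step 1.} To each of the $mN^2$ conjugate pairs in $(\theta,t)$, viewed as a complex number $w$, apply the area preserving embedding
\[
w\mapsto\Big(\frac\delta NX(w/\eps_0),\ \frac N\delta\,\eps_0^2\,Y(w/\eps_0)\Big),\qquad\eps_0=\frac{1-a}{4mN^2}.
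\]
Apply to $(\varphi,\tau)$ a linear symplectic map that contracts~$\tau$. By Lemma~\ref{lem:planar}, we can arrange that the image of the ball satisfies
\begin{equation}\label{eq:step1}
|\theta^l|\le\delta\ \text{ for all }l,\qquad|t|_1\le\frac N\delta(1-\rho),\qquad|\tau|_1\le\eta.
\end{equation}

\noindent\emph{Step 2.} Let $\gamma(\theta)=\exp\theta^1\cdots\exp\theta^m\in U(N)$. Let $h(z,\theta)\in\mathfrak g^m$ have coordinates $\langle\mu(z),(\partial_i\gamma)\gamma^{-1}\rangle$, where $\partial_i$ runs over the coordinate derivatives in~$\theta$. Since $\langle\mu(z),\xi\rangle=\frac12\Im(z^*\xi z)$, the diffeomorphism
\[
(z,\theta,t)\mapsto\big(\gamma(\theta)z,\ \theta,\ t+h(\gamma(\theta)z,\theta)\big)
\]
preserves~$\lambda$. The $l$th block of $h(z,\theta)$ is $R(\theta^l)^T\Ad(\exp\theta^1\cdots\exp\theta^{l-1})^{-1}\mu(z)$. Hence, for $\theta$ as in~\eqref{eq:step1},
\begin{equation}\label{eq:separate}
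|h(y,\theta)-h(y',\theta)|_1\ge\frac m2\,|\mu(y)-\mu(y')|\qquad\text{for all }y,y'\in\C^N.
\end{equation}

\noindent\emph{Step 3.} Apply $(z,\varphi,\tau)\mapsto(e^{2\pi i\varphi}z,\ \varphi,\ \tau+r(z))$, where $e^{2\pi i\varphi}$ acts coordinatewise. This diffeomorphism also preserves~$\lambda$. Afterwards $|\tau-r(z)|_1\le\eta$. In particular $\hat\rho:=\sum\tau_j$ satisfies $|\hat\rho-\rho|\le\eta\le(1-\rho)/2$.

\medskip
\noindent\emph{Step 4.} Consider $F(z,\hat\rho)=f_{\eps(\hat\rho)}(z)$ on $\C^N\times(-\infty,1)$. The pullback of the symplectic form under $F$ differs from the standard form of $\C^N$ by a closed form that vanishes on each slice. By the Poincar\'e lemma with a parameter, this difference is $-dH\wedge d\hat\rho$ for a smooth function $H(z,\hat\rho)$. With $\mathbf 1=(1,\dots,1)$, the map
\[
(z,\varphi,\tau)\mapsto\big(F(z,\hat\rho),\ \varphi+H(z,\hat\rho)\mathbf 1,\ \tau\big)
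\]
is therefore a symplectic immersion. Since $\eps(\hat\rho)\le\frac32\eps(\rho)$, its first component lies in $Z$ on the image of the ball, by~\eqref{eq:inZ}.

\medskip
We claim that the composition is injective when $\eta$ is small. The first three steps are injective. Suppose that Step~4 identifies two distinct points $(z,\theta,t,\varphi,\tau)$ and $(z',\theta',t',\varphi',\tau')$ in the image of the ball. Then $\theta=\theta'$, $t=t'$, $\tau=\tau'$ and $\varphi-\varphi'\in\R\mathbf 1$. Moreover $z\ne z'$, since otherwise $\varphi=\varphi'$ as well. We also have
\begin{equation}\label{eq:double}
f_{\eps(\hat\rho)}(z)=f_{\eps(\hat\rho)}(z'),\qquad|r(z)-r(z')|_1\le2\eta,\qquad|\hat\rho-\rho|\le\eta.
\end{equation}
Before Step~3 the $\C^N$-components were $y=e^{-2\pi i\varphi}z$ and $y'=e^{-2\pi i\varphi'}z'$. The map $\mu$ is equivariant and is constant on Hopf circles, so $|\mu(y)-\mu(y')|=|\mu(z)-\mu(z')|$. As $t=t'$, the vector $h(y,\theta)-h(y',\theta)$ is, up to sign, the difference of the two values of $t$ after Step~1. Put $\rho'=\pi|z'|^2$, so that $|\rho-\rho'|\le2\eta\le1-\rho$. Then \eqref{eq:step1} and~\eqref{eq:separate} give
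\begin{equation}\label{eq:close}
|\mu(z)-\mu(z')|\le\frac{2N}{m\delta}(2-\rho-\rho')\le\frac{6N}{m\delta}(1-\rho).
\end{equation}

Suppose that such pairs exist for a sequence $\eta\to0$, and pass to a subsequence along which $z$ and $z'$ converge. The limits are distinct, because the two values of $x$ differ by a nonzero element of the discrete group~$\Gamma$. By~\eqref{eq:double} the limits satisfy the hypotheses of Lemma~\ref{lem:hopf}, with $\rho\le a<1$. They also satisfy~\eqref{eq:close}. This contradicts~\eqref{eq:m} and proves the claim.

An injective immersion of the closed ball is an embedding. Composing with~\eqref{eq:Z} completes the proof.
\end{proof}

\section{Upper bounds}

The general upper bound is the following known result.

\begin{theorem}[{\cite[Theorem~1.2 and Corollary~3.8]{BC}}]\label{thm:BC}
A closed symplectic toric manifold with moment polytope $P$ has Gromov width at most $\width(P)$.
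\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After scaling, the lower bound for $k=k(n)$ is Proposition~\ref{prop:stable}. It persists for larger $k$, since $B^{2l+2}(a)\subset B^{2l}(a)\times\C$. Conversely, a closed ball in $M\times\C^k$ embeds into $M\times(\PP^1)^k$ when the spheres have a large area~$\ell$. This manifold has moment polytope $P\times[0,\ell]^k$, whose lattice width is at most $\width(P)$. Theorem~\ref{thm:BC} and Lemma~\ref{lem:relation} finish the proof.
\end{proof}

To show that the constant in Theorem~\ref{thm:bound} is optimal, we need a stronger obstruction. It is Gromov's obstruction to packing two balls in $\PP^n$ \cite{Gr85}, transferred to a resolution of a cyclic quotient of~$\PP^n$. For $n=2$, compare~\cite{Ito24}.

We use the following standard facts; see \cite{MP94}, \cite[Section~7.1]{MS17} and~\cite{Par}. The symplectic blowup of a K\"ahler manifold along an embedded ball of capacity $a$ is deformation equivalent to the K\"ahler blowup at a point, and a line in the exceptional divisor has area~$a$. Genus zero Gromov--Witten invariants are invariant under deformation, and a class with a nonzero invariant has non-negative area. If all stable maps in a class, for an integrable complex structure, form a finite set of simple regular spheres, then the invariant is their number.

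\begin{proposition}\label{prop:sharp}
Suppose that $n+1$ is an odd prime. Then there are closed symplectic toric manifolds $M_\eps$ of dimension $2n$, with moment polytopes $P_\eps$, such that
\[
\width(P_\eps)\ge\frac n{n+1},\qquad w_G(M_\eps)\le\frac12+O(\eps)\quad\text{as }\eps\to0.
\]
\end{proposition}

\begin{proof}
In $\R^{n+1}/\R\mathbf 1$, let $\cN'$ be the lattice generated by the standard vectors $e_0,\dots,e_n$. Let $\cN=\cN'+\Z g$, where $g=\frac1{n+1}(0,1,\dots,n)$. We use $\cN$ as the lattice of normal vectors. Let $\Delta$ be the simplex in the dual space with support function
\[
h(u)=\frac1{n+1}\sum_iu_i-\min_iu_i.
\]
Then $\width_u(\Delta)=\max u_i-\min u_i$. Its toric variety is $\PP^n/G$, where $G=\cN/\cN'$ is generated by $\operatorname{diag}(1,\xi,\dots,\xi^n)$ with $\xi=e^{2\pi i/(n+1)}$.

If $u\in\cN'\setminus\{0\}$, then $\width_u(\Delta)\ge1$ and $h(u)\ge\frac1{n+1}$. If $u\in\cN\setminus\cN'$, its coordinates differ by multiples of $\frac1{n+1}$, and they are pairwise distinct because $n+1$ is prime. Hence
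\begin{equation}\label{eq:perm}
\width_u(\Delta)\ge\frac n{n+1},\qquad h(u)\ge\frac n{2(n+1)}\ge\frac1{n+1}.
\end{equation}
In each of the first two inequalities, equality holds exactly when $u$ is a permutation of~$g$.

Choose a Delzant polytope $Q$ whose normal fan refines that of $\Delta$, and put $P_\eps=\Delta+\eps Q$. Then $\width(P_\eps)\ge\frac n{n+1}$. All $M_\eps$ have the same underlying complex manifold $M$, a resolution of $\PP^n/G$. Let $L$ be the nef class on $M$ given by~$\Delta$. Let $A$ be the curve class of the relation $e_0+\dots+e_n=0$. Then $L\cdot A=1$, and $A$ has area $1+O(\eps)$ in~$M_\eps$.

Let $\widetilde M$ be the blowup of $M$ at the identity $o$ of the open torus, and let $e$ be the class of a line in the exceptional divisor. The class $A-2e$ has expected dimension zero, since $c_1(A-2e)=(n+1)-2(n-1)=3-n$. We show that its Gromov--Witten invariant is positive. The facts recalled above then give $2w_G(M_\eps)\le1+O(\eps)$.

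Let $C\subset M$ be a rational curve through~$o$. The points of its normalization that lie over the toric boundary determine nonzero vectors $u^1,\dots,u^r\in\cN$, by the orders of vanishing of characters. These vectors have sum zero, and
\[
L\cdot C=\sum_ih(u^i)\ge h(u^1)+h(-u^1)\ge\frac n{n+1}>\frac12.
\]
Consider a genus zero stable map in the class $A-2e$, and push its cycle forward to~$M$. The multiplicities at $o$ of the resulting components add up to $2+b$, where $b\ge0$ is the total degree of the components in the exceptional divisor. Since $L$ is nef and $L\cdot A=1$, exactly one component $C$ passes through $o$, and it has coefficient one. Thus $\mult_oC=2+b$ and $L\cdot C\le1$.

We claim that all vectors $u^i$ of $C$ lie in~$\cN'$. Otherwise at least two of them, say $u^1$ and $u^2$, lie outside~$\cN'$. Then $r\le3$ by~\eqref{eq:perm}. If $r=2$, then $u^1=-u^2$ is primitive, because the normalization map is birational. If $r=3$, then $h(u^3)=\frac1{n+1}$ and $u^1,u^2$ are permutations of~$g$. They are linearly independent, because $u^2=\pm u^1$ would give $u^3=0$ or $h(u^3)=\frac n{n+1}$. Every nonzero lattice point $v$ of the triangle with vertices $0,u^1,u^2$ has $\width_v(\Delta)\le\frac n{n+1}$, so it is a permutation of~$g$. All permutations of $g$ have the same Euclidean norm, hence $v\in\{u^1,u^2\}$. It follows that $u^1,u^2$ extend to a basis of~$\cN$. In both cases some character has exactly one zero and one pole on the normalization of~$C$. This forces $\mult_oC=1$, a contradiction.

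By the claim, the normalization of $C$ lifts to $\PP^n$, with degree $L\cdot C\le1$. So $C$ is the image of a line through two points of the orbit $G\cdot(1:\dots:1)$. By the Vandermonde determinant, such a line contains no third point of the orbit. Its stabilizer in $G$ is therefore trivial. It meets the coordinate hyperplanes in $n+1$ distinct points, so it avoids the toric strata of codimension two. Away from these strata $G$ acts freely and $M\to\PP^n/G$ is an isomorphism.

Consequently each such line gives a simple immersed sphere in $M$ of class $A$, with normal bundle $\mathcal O(1)^{n-1}$ and exactly two branches through~$o$. In particular $b=0$, and the stable map has no further components. The lift of the sphere to $\widetilde M$ has class $A-2e$ and normal bundle $\mathcal O(-1)^{n-1}$, so it is regular. The set of such lines is finite and nonempty. Hence the invariant is positive.
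\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
The inequalities follow from Lemma~\ref{lem:cw}, Proposition~\ref{prop:lower} and Theorem~\ref{thm:BC}. Optimality is clear for $n=1$, and it is Proposition~\ref{prop:sharp} when $n+1$ is an odd prime.
\end{proof}

\section{Examples}\label{sec:examples}

By Proposition~\ref{prop:lower} and Theorem~\ref{thm:BC}, the equality $w_G(M)=\width(P)$ holds whenever $\cw(P)=\width(P)$. This criterion contains the one used in~\cite{HLS}. There the lower bound comes from a \emph{distorted cross-polytope} of length~$\ell$, that is, from $n$ segments in $P$ through one point whose vectors are $\ell$ times a basis of~$\Z^n$. Such segments clearly give $\cw(P)\ge\ell$. Ito~\cite{Ito26} has a different generalization, in which the segments need not meet but must be triangular with respect to lattice vectors.

\begin{proof}[Proof of Corollary~\ref{cor:equal}]
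The symmetric case is the case $\nu(P)=1$ of Theorem~\ref{thm:bound}. For the second case, put $w=\width(P)$. Let $\mathbf a$ be the only relation of area less than $2w$, and let $I$ be its support.

For $j\in I$, the proof of Lemma~\ref{lem:relation} shows that $\width_{\eta_j}(P)=w$, so $\mathbf a(\eta_j)=\mathbf a$. Thus, after lowering $a_j$ by one, the support of $\mathbf a$ spans a cone of the fan. The set $I$ itself does not span a cone. Hence $a_j=1$, and $I\setminus\{j\}$ spans a cone.

Fix $j\in I$ and a point $p$ lying on all facets indexed by $I\setminus\{j\}$. Let $u\in\Z^n\setminus\{0\}$. If $\width_u(P)\ge2w$, then $\|u\|_p\ge w$ by Lemma~\ref{lem:cw}. Otherwise $\mathbf a(u)=\mathbf a$, so one of $\pm u$ lies in the cone spanned by $I\setminus\{j\}$. This functional is maximal at $p$, and therefore $\|u\|_p=\width_u(P)\ge w$. We conclude that $\cw(P)\ge w$.
\end{proof}

\begin{example}\label{ex:surface}
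Let $P$ be the polygon of \cite[Example~5.3]{HLS}, given by
\begin{align*}
[\eta_1\cdots\eta_9]&=\begin{bmatrix}1&1&0&-1&-2&-1&0&1&1\\0&1&1&1&1&0&-1&-2&-1\end{bmatrix},\\
(\kappa_1,\dots,\kappa_9)&=(6,7,6,6,7,6,6,7,6).
\end{align*}
It is shown there that $\width(P)=12$ and $w_G(M)=21/2$. By Theorem~\ref{thm:main}, we have $w_G(M\times\C^k)=12$ for large~$k$. So stabilization can strictly increase the Gromov width of a toric manifold.
\end{example}

Question~5.6 of~\cite{HLS} asks whether distorted cross-polytopes and Lu's upper bound suffice to determine the Gromov width of monotone toric manifolds. The next example shows that they do not. It applies the classical wedge construction for polytopes.

\begin{example}\label{ex:monotone}
With the data of Example~\ref{ex:surface}, take $57$ variables $y_{ij}$, where $1\le i\le9$ and $1\le j\le\kappa_i$. Define a polytope of dimension $50$ by
\[
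\widehat P=\Big\{y\in\R^{57}_{\ge0} \;\Big|\; \exists\,p\in\R^2:\ \sum_jy_{ij}=\kappa_i-\langle p,\eta_i\rangle\text{ for all }i\Big\},
\]
with the lattice induced by~$\Z^{57}$. At a vertex at most seven coordinates are nonzero. So $p$ is a vertex of $P$, and exactly one $y_{ij}$ is nonzero for each of the seven facets of $P$ not containing~$p$. The $50$ vanishing coordinates form a lattice coordinate system, because $P$ is Delzant. Hence $\widehat P$ is Delzant, with facets $y_{ij}=0$. It is monotone, since $(1,\dots,1)$ has lattice distance one from every facet.

A combination $\sum a_{ij}y_{ij}$ is constant on $\widehat P$ exactly when $a_{ij}=a_i$ is independent of $j$ and $\sum a_i\eta_i=0$. The constant is then $\sum a_i\kappa_i$. By Lemma~\ref{lem:relation}, $\width(\widehat P)=12$, and this is Lu's bound.

On the other hand, the map $y\mapsto p$ is an integral affine surjection onto $P$, and it takes chords to chords. Therefore
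\[
\cw(\widehat P)\le\cw(P)\le w_G(M)=21/2.
\]
So $\widehat P$ contains no distorted cross-polytope of length greater than $21/2$.
\end{example}

The following problems remain open.

\begin{Question}
Can one take $k(n)=1$ in Theorem~\ref{thm:main}?
\end{Question}

\begin{Question}
What is the best constant in Theorem~\ref{thm:bound} when $n+1$ is composite?
\end{Question}

\begin{Question}
Does the monotone manifold of Example~\ref{ex:monotone} have Gromov width~$12$? More generally, as asked in~\cite{HLS}, is $w_G(M)=\width(P)$ for all toric Fano manifolds?
\end{Question}

\end{document}
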